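\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thrm}[prop]{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\title{The Kodaira dimension of Hermitian modular fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Kodaira dimension of the Hermitian modular variety of degree two over the ring of integers of every imaginary-quadratic field. It is of general type with exactly twenty exceptions. Eight of these are uniruled, six have Kodaira dimension zero, four have Kodaira dimension one, and the two attached to $\Q(\sqrt{-95})$ and $\Q(\sqrt{-119})$ have Kodaira dimension three. The lower bounds come from theta lifts and the upper bounds from evaluating Jacobi forms on rational elliptic surfaces.
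\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an imaginary-quadratic field of discriminant $-D$. The quotient $$X_K=\mathrm{SU}_{2,2}(\mathcal{O}_K)\backslash\mathbf{H}_2$$ of the Hermitian upper half-space of degree two is a quasiprojective fourfold. It is a moduli space of principally polarized abelian fourfolds of Weil type with multiplication by $\mathcal{O}_K$, and its rational functions are quotients of Hermitian modular forms. One computes rings of such forms in order to learn what kind of variety $X_K$ is, and in particular whether these abelian fourfolds can be described by free parameters. The basic invariant in this question is the Kodaira dimension $\kappa(X_K)$ of a smooth projective model.

Generators for the graded rings were found by Dern and Krieg \cite{DK1}, \cite{DK2} for $D=3,4,8$ and by Williams \cite{W} for $D=7,11$. Wang and Williams \cite{WW} showed that the quotient of $X_K$ by its natural involution is birational to a weighted projective space for $D=4,7,8,11,15,19,20,24$. In the other direction, Horinaga and Maeda \cite{HM2} recently proved that Hermitian modular varieties of sufficiently large degree are of general type. In degree two their theorem gives $\kappa(X_K)\ge0$ for $D\notin\{3,4,7,8,11,15,20,23\}$, and their results on canonical singularities \cite{HM1} exclude this degree. We settle the problem for all $K$. The result is an analogue of the classification of Hilbert modular surfaces by Hirzebruch, Van de Ven and Zagier (see \cite{HZ}).

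\begin{thrm}\label{main}
The Kodaira dimension of $X_K$ is
$$\kappa(X_K)=\begin{cases}-\infty: & D=3,4,7,8,11,15,20,23;\\ 0: & D=19,24,31,35,39,47;\\ 1: & D=40,55,56,71;\\ 3: & D=95,119;\\ 4: & \text{otherwise}.\end{cases}$$
In the first eight cases $X_K$ is uniruled.
\end{thrm}

The proof also shows that $X_K$ is of general type if and only if there is a nonzero cusp form of weight three. We do not address the rationality of the eight uniruled fourfolds.

The model for the argument is the $j$-line. An $m$-canonical form on it would be a modular form of weight $k=2m$ vanishing to order at least $m$ at the cusp, and the valence formula allows only $k/12$. We show that the $m$-canonical forms on $X_K$, for $D>4$, are exactly the modular forms of weight $4m$ that vanish to order $m$ on all boundary divisors. A cusp form of weight three then forces general type, as in the low weight cusp form trick of Gritsenko, Hulek and Sankaran \cite{GHS}. Following Gritsenko's work on paramodular threefolds \cite{G}, we obtain such forms as Maass lifts, and this leaves twenty fields.

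For those fields we need a sharp substitute for the valence formula. Estimates of this kind, through the first Fourier--Jacobi coefficient or the convex hull of the Fourier support, go back to Aoki \cite{A} and Poor--Yuen \cite{PY}. We evaluate the first Fourier--Jacobi coefficient on a rational elliptic surface with one or two sections and count zeros on the base. Two explicit families of surfaces give sharp bounds in all twenty cases. For $D=95,119$ the lower bound requires one more form, which we build from meromorphic lifts with poles on disjoint Heegner divisors. Arrangements of disjoint Heegner divisors were used for a different purpose in \cite{WW}.

Section 2 recalls modular forms, Jacobi forms and lifts. Section 3 describes the pluricanonical forms and section 4 proves the two valence inequalities. Theorem \ref{main} is the union of Theorems \ref{general}, \ref{small} and \ref{three}, which are proved in sections 5, 6 and 7.

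\section{Preliminaries}

We write $e(t)=e^{2\pi it}$, and $[a,b,c]$ for the binary form $ax^2+bxy+cy^2$.

\subsection{Hermitian and orthogonal modular forms}
Let $Q$ be a positive-definite binary form in the principal genus of discriminant $-D$ and let $A=(\Z^2,Q)$. Put $$M=\Z\oplus A\oplus\Z,\quad N(r,\lambda,s)=rs-Q(\lambda),\quad L=\mathrm{II}_{1,1}\oplus M,$$ with bilinear form normalized by $(v,v)=2N(v)$. Let $\mathcal{C}$ be the cone $N>0$, $r>0$. We identify $\mathbf{H}_2$ with the tube domain of points $Z=(\tau,z,w)\in M\otimes\C$ with $\mathrm{im}\,Z\in\mathcal{C}$, and write $z=(x,y)$. Then $\mathrm{SU}_{2,2}(\mathcal{O}_K)$ acts as the group $\Gamma$ of elements of $\mathrm{SO}^+(L)$ that are trivial on $L'/L$ \cite[Theorem 2]{HK}.

The corresponding subgroup $\Gamma^+$ of $\mathrm{O}^+(L)$ is generated by $\Gamma$ and the involution $\iota$ that swaps $\tau$ and $w$. A form in $M_k(\Gamma)$ is \emph{symmetric} if it is invariant under $\Gamma^+$. This is the graded symmetry of \cite{W}.

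Up to isometry $M$ does not depend on $Q$, and every automorphism of the discriminant form $M'/M=L'/L$ is induced by an isometry of $M$ preserving $\mathcal{C}$ \cite{N}. We may therefore change $Q$ within its genus whenever convenient. Since $-D$ is fundamental, $L'/L$ has no nonzero isotropic element. Hence there is only one zero-dimensional cusp, and every one-dimensional cusp comes from a splitting $L=\mathrm{II}_{2,2}\oplus A(-1)$ with $A$ as above.

Let $M^+$ be the set of nonzero vectors of $M$ in the closure of $\mathcal{C}$. For a modular form $F=\sum_{T\in M'}c(T)e((T,Z))$ and $v\in M^+$, define $$\ord_vF=\min\{(T,v):\;c(T)\ne0\},\qquad \ord\,F=\min_{v\in M^+}\ord_vF.$$ Each $\ord_v$ is a valuation, and $\ord\,F$ does not depend on the splitting of $L$. Cusp forms have $\ord\,F\ge1$. For $v_0=(0,0,1)$, the number $\ord_{v_0}F$ is the index of the first nonzero coefficient in the Fourier--Jacobi expansion $F=\sum_\mu\varphi_\mu(\tau,z)e(\mu w)$.

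\subsection{Jacobi forms}
Let $\varphi=\sum c(n,\ell)q^ne(\ell(z))$, $q=e(\tau)$, be a weak Jacobi form in one or two elliptic variables. For an integer $r\ge1$ and an integral vector $\lambda$ put $$\nu_{r,\lambda}(\varphi)=\min\{rn+\ell(\lambda):\;c(n,\ell)\ne0\}.$$ The terms that attain the minimum form a Laurent polynomial, the \emph{initial part} of $\varphi$. Initial parts are multiplicative, so $\nu_{r,\lambda}$ extends to a valuation on quotients. We abbreviate the order in $q$ by $\nu_0=\nu_{1,0}$.

\begin{lem}\label{lead}
Let $F\neq0$ be symmetric with $\ord\,F\ge m$, and let $\varphi$ be its first nonzero Fourier--Jacobi coefficient, of index $\mu Q$. Then $\mu\ge m$ and $\nu_0(\varphi)\ge\mu$, and for $1\le r'\le r$, $$\nu_{r,\lambda}(\varphi)\ge m-\beta\mu,\quad\text{where}\;\;\beta=\lceil Q(\lambda)/r'\rceil-(r-r').$$
\end{lem}
\begin{proof}
We have $\mu=\ord_{v_0}F\ge m$, and invariance under $\iota$ gives $\nu_0(\varphi)\ge\mu$. The vector $(r',\lambda,\lceil Q(\lambda)/r'\rceil)$ lies in $M^+$, which gives the claim for $r=r'$. Finally $\nu_{r,\lambda}\ge\nu_{r',\lambda}+(r-r')\nu_0$.
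\end{proof}

\subsection{Theta blocks}
Let $$\vartheta(z)=q^{1/8}(\zeta^{1/2}-\zeta^{-1/2})\prod_{n\ge1}(1-q^n)(1-q^n\zeta)(1-q^n\zeta^{-1}),\quad\zeta=e(z),$$ and let $\theta=\vartheta/\eta^3$, a weak Jacobi form of weight $-1$ and index $1/2$. All weak Jacobi forms in sections 4 and 6 have the multiplier of a product of $\theta$'s of the same index. For an integral linear form $\ell\neq0$ the product expansion shows that
\begin{equation}\label{nutheta}
\nu_{r,\lambda}(\theta(\ell(z)))=-\tfrac12|\ell(\lambda)|\quad\text{if}\;|\ell(\lambda)|\le r.
\end{equation}
Up to a monomial, the initial part is $1-e(\ell(z))$ if $\ell(\lambda)=0$, it is $1$ if $0<|\ell(\lambda)|<r$, and it is $1-qe(\mp\ell(z))$ if $\ell(\lambda)=\pm r$.

If $R^+$ is the set of positive roots of a root system of rank $n$, then $\eta^{n-|R^+|}\prod_{\alpha\in R^+}\vartheta(\alpha(z))$ is a holomorphic Jacobi form of weight $n/2$ with character. This follows from the Macdonald identities; see \cite[section 10]{GSZ}. We use it for $A_1,A_2,B_2$ and $A_3$.

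Products of specializations of these forms are again holomorphic. Suppose such a product has the shape $\prod_{i=1}^8\vartheta(\ell_i(z))$ or $\eta^{-3}\prod_{i=1}^9\vartheta(\ell_i(z))$, with nonzero integral linear forms satisfying $\sum\ell_i^2=2Q$. It has $q$-order one, so it is a Jacobi form of weight $4$ or $3$ and index $Q$ with trivial character. It is a cusp form, because $A'/A$ has no nonzero isotropic element and the constant term vanishes.

\subsection{Lifts}\label{lifts}
The Maass lift \cite{G} sends a Jacobi cusp form $\varphi$ of weight $k$ and index $Q$ to the symmetric cusp form $\sum_{n\ge1}(\varphi|V_n)e(nw)$ of weight $k$, whose first Fourier--Jacobi coefficient is $\varphi$.

We also need meromorphic lifts. Let $d>0$, and let $\gamma\in M'/M$ satisfy $\gamma\ne-\gamma$ and $N(\gamma)\equiv-d/D$ mod $\Z$. A vector $T\in L'$ has \emph{type} $(d,\gamma)$ if it has norm $-d/D$ and class $\pm\gamma$.

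There is a nearly-holomorphic modular form of weight two for the Weil representation with principal part $q^{-d/D}(\mathfrak{e}_\gamma-\mathfrak{e}_{-\gamma})$. Indeed, by \cite[Theorem 3.1]{B2} the obstructions are holomorphic forms of weight zero, that is, invariant vectors. An invariant vector is supported on isotropic elements, so there are none. Write $c(T)$ for the coefficient of $q^{N(T)}\mathfrak{e}_T$ in this form. Then $c(-T)=-c(T)$, and hence $c(T)=0$ if $N(T)=0$.

By \cite[Theorem 14.3]{B1}, its lift $P_{d,\gamma}$ is a meromorphic modular form of weight three for $\Gamma$. Its only singularities are triple poles on the divisors $T^\perp$ with $T$ of type $(d,\gamma)$. The hyperplanes orthogonal to such $T\in M'$ cut $\mathcal{C}$ into Weyl chambers, and for $\mathrm{im}\,Z$ of large norm in a chamber $W$,
\begin{equation}\label{borch}
P_{d,\gamma}(Z)=\sum_{\substack{T\in M'\\ (T,W)>0}}\;\sum_{n\ge1}n^2c(T)\,e(n(T,Z)).
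\end{equation}

\section{Pluricanonical forms}

Let $\tilde X$ be a resolution of the Baily--Borel compactification of $X_K$, with canonical bundle $\omega$. For sufficiently divisible $j\in\Z$ let $\mathcal{L}^j$ be the pullback to $\tilde X$ of the line bundle of modular forms of weight $j$. It is big and base-point free for $j>0$. If $F\in M_{4m}(\Gamma)$ then $F\,(dZ)^m$ is $\Gamma$-invariant. The fourfold $X_K$ has non-canonical singularities, but we will see that they impose no further conditions.

\begin{prop}\label{pluri}
(i) Every section of $\omega^m\otimes\mathcal{L}^j$, $m\ge1$, is given by a modular form $F$ of weight $4m+j$ with $\ord\,F\ge m$.

(ii) If $D>4$, then every $F\in M_{4m}(\Gamma)$ with $\ord\,F\ge m$ defines a section of $\omega^m$.
\end{prop}
\begin{proof}
(i) Regular pluricanonical forms stay holomorphic under pullback by meromorphic maps from complex manifolds. Apply this to $\mathbf{H}_2$, and to the partial compactification of $\mathbf{H}_2/M$ which adds the divisor belonging to a primitive $v\in M^+$. Along that divisor $dZ$ has a simple pole and $F$ has order $\ord_vF$. Moreover $\mathcal{L}^{|j|}$ is generated there by any modular form with nonzero constant term, and such a form has order zero.

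(ii) Take a toroidal compactification for a regular admissible fan \cite{AMRT}. It is locally the quotient of a smooth chart by a finite group. Since $\ord\,F\ge m$, we have $F\,(dZ)^m=f\,(du)^m$ with $f$ holomorphic on each chart.

We use the criterion of Reid and Tai \cite{R}, \cite{T} in the following form. For each $g\ne1$ in the stabilizer of a point, choose coordinates $u_i$ on which $g$ acts by $e(a_i)$, $0\le a_i<1$. The form is regular on a resolution of the quotient provided that, for all such $g$,
\begin{equation}\label{RT}
\sum_ia_i(n_i+m)\ge m\quad\text{for every monomial}\;\prod u_i^{n_i}\;\text{of}\;f.
\end{equation}
(Along a divisor with inertia group of order $p$ and a suitable generator $g$, the function $u_i$ vanishes to order at least $pa_i$. The form then vanishes to order at least $m(p-1)$, which is what is needed to descend.) Condition \eqref{RT} is automatic if the \emph{age} $\sum a_i$ is at least one.

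For any splitting $L=\mathrm{II}_{2,2}\oplus A(-1)$, the form $F$ vanishes to order at least $8m$ along the surface $z=0$. Indeed, if the order is $n$, then a nonzero Taylor coefficient of order $n$ is a modular form of weight $4m+n$ in $w$ which is divisible by $e(mw)$, so $4m+n\ge12m$. Therefore \eqref{RT} also holds if the fixed point lies on such a surface and $g$ has the eigenvalue $e(1/6)$ in both normal directions. We show that every $g$ of age less than one is of this kind.

\emph{Interior points.} Since $\det g=1$, the eigenvalues of $g$ on $L\otimes\C$ are $e(\pm t)$ on the positive plane and $e(\pm t_1),e(\pm t_2)$ on its complement. The tangent eigenvalues are $e(t\pm t_1),e(t\pm t_2)$, so the age is congruent to $4t$ mod $\Z$. It is nonzero because $-1\notin\Gamma$.

Suppose the age is less than one. Then $4t\notin\Z$, and after replacing $g$ by $h=\pm g$ we can assume $0<t<1/2$. Each pair $e(t\pm t_i)$ contributes $2t$ or $2t+1$. Hence $t<1/4$, and $t_1,t_2$ can be chosen with $|t_i|\le t$. So every eigenvalue $\xi$ of $h$ has positive real part. The algebraic integer $\xi+\xi^{-1}-1$ has all conjugates in $(-1,1]$ and is therefore $0$ or $1$. It follows that $t=1/6$ and $(h-1)(h^2-h+1)=0$. The projector $h^2-h+1$ is integral, so $$L=L_1\oplus L_0,\quad L_1=\ker(h^2-h+1),\quad L_0=\ker(h-1).$$ If $g=-h$, then $g-1$ divides $3$ on $L_1$ and $2$ on $L_0$. Then $6$ annihilates $L'/L$, which is impossible for $D>4$. So $g=h$, and $g-1$ is invertible on $L_1$. Thus $L_1$ is even unimodular, and its signature forces $L_1=\mathrm{II}_{2,2}$. The fixed point lies on the corresponding surface $z=0$ and the normal eigenvalues are $e(1/6)$.

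\emph{One-dimensional cusps.} An element of the stabilizer of the cusp acts on $A$ by a rotation which is trivial on $A'/A$. For $D>4$ this rotation is the identity, so the stabilizer is the Jacobi group. It acts on the chart with coordinates $(\tau,z,e(w))$. If $g$ acts nontrivially and has a fixed point, then its image $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\Z)$ is not the identity. Three of the tangent eigenvalues are $e(2t),e(t),e(t)$, where $e(t)=(c\tau+d)^{-1}$ has order $2,3,4$ or $6$. The age is at least one unless $t=1/6$. In that case $1-e(t)$ is an automorphism of $\C/(\Z\tau+\Z)$, so the fixed point is equivalent to one with $z=0$, and the normal eigenvalues are $e(1/6)$.

\emph{The zero-dimensional cusp} (compare \cite{GHS} and the appendix of \cite{Ma}). Here $g$ acts on the torus $M\otimes\C^\times$ through an element of $\mathrm{SO}(M)$ of finite order. Its age on $M\otimes\C$ is a positive integer. Suppose $g$ fixes a point in the orbit belonging to a regular cone $\sigma$. The tangent space of the orbit is $(M\otimes\C)/\langle\sigma\rangle$, and on the normal space $g$ permutes the lines belonging to the rays of $\sigma$. A cycle of length $n$ contributes at least $(n-1)/2$ to the age at the point, and it contributes exactly $(n-1)/2$ to the age on $M\otimes\C$. So the age at the point is at least one.
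\end{proof}

\begin{lem}\label{crit}
(i) If $D>4$ and there is a nonzero cusp form of weight three, then $\kappa(X_K)=4$.

(ii) If $k\ge4\,\ord\,F$ for all nonzero symmetric forms $F$ of all weights $k$, then $\kappa(X_K)\le3$.

(iii) If $k\ge5\,\ord\,F$ for all such $F$, then $X_K$ is uniruled.
\end{lem}
\begin{proof}
(i) If $F$ is the cusp form, then $F^mM_m(\Gamma)\subseteq H^0(\omega^m)$, and $\dim M_m(\Gamma)$ grows like $m^4$.

In (ii) and (iii), passing to $F\cdot(F\circ\iota)$ shows that the inequality holds without the assumption of symmetry. If $\omega$ is big then $\omega^m\otimes\mathcal{L}^j$ has a nonzero section for some $m>0>j$. If $\omega$ is pseudoeffective then it has one for some $0<j<m$. By Proposition \ref{pluri}(i), these contradict the assumptions of (ii) and (iii) respectively. A smooth projective variety whose canonical bundle is not pseudoeffective is uniruled \cite{BDPP}.
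\end{proof}

\section{Jacobi forms on rational elliptic surfaces}

A meromorphic Jacobi form $f$ of weight $k$ and index zero is a function of an elliptic curve, an invariant differential and one or two points. We evaluate it on Weierstrass equations $$Y^2+a_1XY+a_3Y=X^3+a_2X^2,\qquad a_i\in\C[u],\;\deg a_i\le i,$$ with the standard differential and with given sections, the first of which is $P=(0,0)$. The result is a meromorphic section of $\mathcal{O}(k)$ on the $u$-line. We call a section of the surface \emph{integral} if it never meets the zero section. This holds if its coordinates are polynomials of degrees at most $2$ and $3$.

Assume that all singular fibers are multiplicative. Assume also that $f$ is a weak Jacobi form divided by factors $\theta(\ell(z))$ for which the corresponding combinations $\ell$ of the sections are integral. Then $f$ is holomorphic at the smooth fibers.

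Consider a fiber of type $I_r$ at which the sections meet the components $\pm\lambda$ mod $r$. In the Tate uniformization, $q$ vanishes to order $r$ and the multiplicative coordinates of the sections have orders $\lambda$. Substituting into the Fourier series shows that the numerator of $f$ has order at least $\nu_{r,\lambda}$. The factors of the denominator have order exactly $\nu_{r,\lambda}$, by integrality. So unless $f$ vanishes identically on the surface,
\begin{equation}\label{degree}
\sum_{\text{singular fibers}}\nu_{r,\lambda}(f)\le k.
\end{equation}
A section meets a component other than the identity component exactly when it passes through the node of the Weierstrass fiber. If $a_3=la_2$, then the discriminant is
\begin{equation}\label{disc}
-l^2a_2^3\,\big(a_1^3(a_1-l)+a_2(8a_1^2-36a_1l+27l^2)+16a_2^2\big).
\end{equation}
The two configurations of fibers below occur in the tables of Oguiso and Shioda \cite{OS}. We give equations because we need the surfaces to pass through a general point of the moduli space.

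\begin{prop}\label{rank1}
Let $g(\tau,y)\ne0$ have weight $k$ and index $t$, and suppose it is a weak Jacobi form divided by a power of $\theta(y)\theta(2y)$. Then $$3\nu_0(g)+\nu_{2,1}(g)+\nu_{3,1}(g)+\nu_{4,1}(g)\le k-t.$$ If $3n_0+n_2+n_3+n_4=k-t$, then the conditions $\nu_0(g)\ge n_0$ and $\nu_{r,1}(g)\ge n_r$ for $r=2,3,4$ determine $g$ up to a scalar.
\end{prop}
\begin{proof}
Consider $$Y^2+(l_2+l_4)XY+l_2l_3l_4Y=X^3+l_3l_4X^2,\qquad P=(0,0).$$ A general pointed elliptic curve has this form for a unique point $(l_2:l_3:l_4)\in\mathbb{P}^2$. This follows from the Tate normal form, since one can solve for the $l_i$ in terms of $a_1,a_2,a_3$. By \eqref{disc} the discriminant is $-l_2^2l_3^3l_4^4C$, where $$C=a_1^3+l_3(8a_1^2-36a_1l_2+27l_2^2)+16l_3^2l_4,\qquad a_1=l_2+l_4.$$ The cubic $C$ is coprime to $l_2l_3l_4$. It is reduced, because as a quadratic polynomial in $l_3$ it is primitive with discriminant $l_2(9l_2-8a_1)^3$.

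Restrict to a general line in $\mathbb{P}^2$. We obtain a fiber $I_r$ at $l_r=0$ for $r=2,3,4$, and three fibers $I_1$. The sections $P$ and $2P$ are integral, as $-2P=(-l_3l_4,0)$. The section $P$ passes through the nodes of the three reducible fibers, and $2P$ passes through the node at $l_4=0$. Hence $P$ meets the component $\pm1$ in each of them.

Now apply \eqref{degree} to $f=g/\theta(y)^{2t}$. This has weight $k+2t$, and $\nu_{r,1}(f)=\nu_{r,1}(g)+t$ by \eqref{nutheta}, so we get the inequality. In the case of equality the divisor of $f$ on a general line is completely determined. The quotient of two such forms is then constant on general lines and hence constant.
\end{proof}

\begin{prop}\label{rank2}
Let $\varphi\ne0$ be a Jacobi form of weight $k$ and index $\mu\cdot[a,b,c]$. Then $$2\nu_0(\varphi)+\nu_{2,(1,0)}(\varphi)+\nu_{2,(0,1)}(\varphi)+\nu_{3,(1,1)}(\varphi)+\nu_{3,(1,-1)}(\varphi)\le k-(a+c)\mu.$$
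\end{prop}
\begin{proof}
For parameters $\rho,\sigma$ put $l=\rho(u-1)-\sigma$ and consider $$Y^2+(l+u+1)XY-\sigma luY=X^3-(\sigma+1)uX^2,\qquad P=(0,0),\quad P'=(\sigma u,-\sigma u).$$ A general elliptic curve with two points occurs in this family. To see this, put it in Tate normal form with respect to $P$ and rescale so that $P'=(X_0,-X_0)$. Set $u=-a_2-X_0$, $\sigma=X_0/u$ and $l=-a_3/X_0$. The condition that $P'$ lies on the curve then reads $a_1=l+u+1$.

The line $Y=-X$ meets the curve in $P$, $P'$ and $-(P+P')=(-l,l)$, so these three sections are integral. At $u=1$ the point $P'$ is singular, so the discriminant has at least a double zero there. By \eqref{disc} it equals $u^3l^2(u-1)^2$ times a polynomial of degree at most two. For $(\rho,\sigma)=(-3,1)$ it is $$u^3(3u-2)^2(u-1)^2(8u^2+9u+108),$$ and $c_4\ne0$ at $u=0,2/3,1,\infty$. So for general parameters there are two fibers $I_1$ and the following four reducible fibers:
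$$\begin{array}{c|cccc}
\text{place} & l=0 & u=1 & u=\infty & u=0\\ \hline
\text{type} & I_2 & I_2 & I_3 & I_3\\
\text{which of}\;P,\,P',\,P+P'\;\text{meet the node} & P,\,P+P' & P',\,P+P' & \text{all} & P,\,P'\\
\lambda & (1,0) & (0,1) & (1,1) & (1,-1)
\end{array}$$
Apply \eqref{degree} to $$f=\varphi\cdot\big(\theta(x)^{2a-b}\theta(y)^{2c-b}\theta(x+y)^{b}\big)^{-\mu},$$ which has index zero and weight $k+(2a+2c-b)\mu$. By \eqref{nutheta}, the valuations at the four reducible fibers add up to $-3/2$ for $\theta(x)$ and $\theta(y)$, and to $-2$ for $\theta(x+y)$. This gives the claim.
\end{proof}

\section{Fourfolds of general type}

In this section and the next we take $Q=[1,b,c]$ with $b\in\{0,1\}$ and $D=4c-b$. For $\delta\equiv b$ mod $2$ put $$\Theta_\delta=\vartheta\big(x+\tfrac{b+\delta}{2}y\big)\,\vartheta\big(x+\tfrac{b-\delta}{2}y\big).$$ The product $\Theta_\delta\prod_i\vartheta(n_iy)$ has index $Q$ if and only if
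\begin{equation}\label{index}
D=\delta^2+2\sum_in_i^2.
\end{equation}

\begin{thrm}\label{general}
If $D$ is not one of the twenty numbers in Theorem \ref{main}, then there is a nonzero Maass cusp form of weight three and $X_K$ is of general type.
\end{thrm}
\begin{proof}
By Lemma \ref{crit} it is enough to find a Jacobi cusp form of weight three and index $Q$. We use two families of theta blocks.

(A) Call $S$ \emph{admissible} if $S=s_1^2+s_2^2+s_3^2$ with integers $s_i$ of equal parity and distinct absolute values. If $D=\delta^2+2n^2+2S$ with $n\ne0$ and $S$ admissible, we take $$\eta^{-3}\,\Theta_\delta\,\vartheta(ny)\prod_{i<j}\vartheta\big(\tfrac{s_i+s_j}2y\big)\vartheta\big(\tfrac{s_i-s_j}2y\big).$$ This belongs to the root system $3A_1\oplus A_3$.

(B) Suppose $D=3(\delta^2+s_1^2+s_2^2)+2(n_1^2+n_2^2)$, where $\delta$ is even, $\delta n_1n_2\ne0$, and $s_1,s_2$ are odd with $|s_1|\ne|s_2|$. Then we take $$\eta^{-3}\,\Theta_\delta\,\vartheta(\delta y)\cdot\vartheta(s_1y)\vartheta(s_2y)\vartheta\big(\tfrac{s_1+s_2}2y\big)\vartheta\big(\tfrac{s_1-s_2}2y\big)\cdot\vartheta(n_1y)\vartheta(n_2y).$$ This belongs to $A_2\oplus B_2\oplus2A_1$.

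A positive integer $S$ is admissible if $S\equiv20$ mod $32$, or if $S\equiv35$ mod $40$ and $25\nmid S$. Indeed, $S$ is a sum of three squares by Legendre's theorem, and these have equal parity. It is not of the form $s^2+2s'^2$: in the first case $S/4\equiv5$ mod $8$, and in the second case the prime $5$, which is inert in $\Q(\sqrt{-2})$, divides $S$ exactly once.

Each row of Table 1 lists values $B=\delta^2+2n^2$ with $n\ne0$. For each $D$ in the row, exactly one of them satisfies the stated congruence. We put $S=(D-B)/2$, which has the required residue and is positive when $D>B$.

\begin{table}[htbp]
\centering
\caption{Discriminants covered by family (A)}
\begin{tabular}{llll}
\hline
$D$ & $B$ & $D-B$ & Not covered\\
\hline\hline
$3$ mod $8$ & $3,11,19,27,43,51,59,99$ & $40$ mod $64$ & $3,11,19,35$\\
$8$ mod $16$ & $32,48,128,144$ & $40$ mod $64$ & $8,24,40,56,104,120$\\
$7$ mod $8$, $5\nmid D$ & $9,17,33,41,57,73,81,129$ & $70$ mod $80$ & $7,23,31,39,47,71,119,231$\\
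$7$ mod $8$, $5\mid D$ & $225,425$ & $70$ mod $80$ & $15,55,95,215,255,335,415$\\
\hline
\end{tabular}
\end{table}

In the last row $25\nmid S$ because $25\nmid D$. If $25\mid S$ in the third row, then $S\equiv75$ mod $200$, and we replace $B$ by $89,97,113,121,137,153,241,209$ respectively. This lowers $S$ by $40$ or $80$ and gives an admissible number, except when $D=231$.

It remains to treat $D\equiv4$ mod $16$. Every positive $R\equiv14$ mod $16$ is a sum of three squares $\delta^2+s_1^2+s_2^2$ with $\delta\equiv2$ mod $4$ and $s_1,s_2$ odd. Here $|s_1|\ne|s_2|$, since otherwise $R\equiv6$ mod $16$. Taking $n_1^2+n_2^2\in\{5,13,45\}$ in (B) covers all these $D$ except $4,20,84$.

Finally, $D=84,104,120,231$ are covered by (A) with $S=20,40,56,59$ and $B=44,24,8,113$. The values $D=215,255,335,415$ are covered with $S=91=1+9+81$ and $B=33,73,153,233$. Exactly the twenty numbers of Theorem \ref{main} are left.
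\end{proof}

\section{Fourfolds of Kodaira dimension at most one}

We reduce Jacobi forms of index $\mu Q$ to Jacobi forms in the single variable $y$ by means of $$U=\theta(x)\theta(x+by),\qquad V=\theta(x-y)\theta(x+(b+1)y).$$ These have weight $-2$ and indices $[1,b,b/2]$ and $[1,b,1+3b/2]$. Both are invariant under the reflection $x\mapsto-x-by$, which lies in $\Gamma^+$.

Put $\varepsilon_2=0$ and choose $\varepsilon_3,\varepsilon_4\in\{0,1\}$. For $r=2,3,4$ let $\beta_r$ be any of the numbers $\beta$ of Lemma \ref{lead} for $r$ and $\lambda=(\varepsilon_r,1)$. Note that $Q(\varepsilon_r,1)=c+(1+b)\varepsilon_r$.

\begin{lem}\label{reduce}
Let $F\ne0$ be symmetric of weight $k$ with $\ord\,F\ge m$. Its first nonzero Fourier--Jacobi coefficient, of index $\mu Q$, has a unique expansion $$\varphi=\sum_{i+j=\mu}g_i(\tau,y)\,U^iV^j.$$ For every $i$ with $g_i\ne0$,
\begin{equation}\label{key}
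k\ge3m+(3+c-\beta_2-\beta_3-\beta_4)\mu+(\varepsilon_3+\varepsilon_4+b-2)i.
\end{equation}
If equality holds, then $g_i$ is determined up to a scalar by $k,m,\mu,i$.
\end{lem}
\begin{proof}
On $x=0$ we have $U=0$ and $V=-\theta(y)\theta((b+1)y)$. Put $g_0=(\varphi/V^\mu)|_{x=0}$. Then $\varphi-g_0V^\mu$ vanishes on $x=0$ and is invariant under the reflection, so it is divisible by $U$. Repeating this $\mu$ times leaves a form of index zero in $x$, which is independent of $x$. We obtain the expansion. Each $g_i$ is of the kind considered in Proposition \ref{rank1}, with weight $k+2\mu$ and index $(c-b/2)\mu-(1+b)j$.

Let $\nu$ be $\nu_0$ or one of the $\nu_{r,(\varepsilon_r,1)}$. The initial part of $V/U$ depends on $x$. Indeed, for $\nu_0$ and for $\varepsilon_r=0$ it has a pole along $e(x)=1$, and for $\varepsilon_r=1$ it has a zero along $e(x-y)=1$. The initial parts of the $g_i$ do not depend on $x$. Hence there is no cancellation in the sum, and $\nu(g_iU^iV^j)\ge\nu(\varphi)$ for every $i$.

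By \eqref{nutheta}, $\nu_{r,(\varepsilon_r,1)}$ takes the value $-\varepsilon_r-b/2$ on $U$ and $-1-b/2$ on $V$. So Lemma \ref{lead} yields $$\nu_0(g_i)\ge\mu,\qquad\nu_{r,1}(g_i)\ge m-\beta_r\mu+b\mu/2+\varepsilon_ri+j.$$ Substituting these bounds into Proposition \ref{rank1} gives both claims.
\end{proof}

Table 2 gives our choices. We take $r'=r$ in Lemma \ref{lead}, except in the starred entries where $r'=r-1$. The last column lists solutions $(\delta,\Sigma)$ of $D=\delta^2+2\Sigma$ in which $\Sigma$ is a sum of six nonzero squares.

\begin{table}[htbp]
\centering
\caption{The inequality \eqref{key} and theta blocks of weight four}
\begin{tabular}{rcccll}
\hline
$D$ & $b,c$ & $\varepsilon_3,\varepsilon_4$ & $\beta_2,\beta_3,\beta_4$ & Lower bound for $k$ & $(\delta,\Sigma)$\\
\hline\hline
3 & $1,1$ & $0,1$ & $0^*,1,1$ & $3m+2\mu$ & \\
4 & $0,1$ & $1,1$ & $0^*,1,1$ & $3m+2\mu$ & \\
7 & $1,2$ & $0,1$ & $1,1,1$ & $3m+2\mu$ & \\
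8 & $0,2$ & $1,1$ & $1,1,1$ & $3m+2\mu$ & \\
11 & $1,3$ & $1,0$ & $2,2,0^*$ & $3m+2\mu$ & \\
15 & $1,4$ & $1,0$ & $2,2,1$ & $3m+2\mu$ & \\
20 & $0,5$ & $1,1$ & $3,2,1^*$ & $3m+2\mu$ & \\
23 & $1,6$ & $0,1$ & $3,2,2$ & $3m+2\mu$ & \\
\hline
19 & $1,5$ & $0,0$ & $3,2,1^*$ & $3m+\mu+j$ & $(1,9)$\\
24 & $0,6$ & $0,1$ & $3,2,2$ & $3m+\mu+j$ & $(0,12)$\\
31 & $1,8$ & $0,0$ & $4,3,2$ & $3m+\mu+j$ & $(1,15)$\\
35 & $1,9$ & $0,0$ & $5,3,2^*$ & $3m+\mu+j$ & $(1,17)$\\
39 & $1,10$ & $1,1$ & $5,4,3$ & $3m+\mu+i$ & $(3,15)$\\
47 & $1,12$ & $0,0$ & $6,4,3$ & $3m+\mu+j$ & $(1,23)$\\
\hline
40 & $0,10$ & $1,1$ & $5,4,3$ & $3m+\mu$ & $(0,20),(4,12)$\\
55 & $1,14$ & $0,1$ & $7,5,4$ & $3m+\mu$ & $(3,23),(5,15)$\\
56 & $0,14$ & $1,1$ & $7,5,4$ & $3m+\mu$ & $(0,28),(4,20)$\\
71 & $1,18$ & $0,1$ & $9,6,5$ & $3m+\mu$ & $(1,35),(5,23)$\\
\hline
\end{tabular}
\end{table}

\begin{thrm}\label{small}
(i) For $D=3,4,7,8,11,15,20,23$ the fourfold $X_K$ is uniruled.

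(ii) For $D=19,24,31,35,39,47$ the symmetric part of the canonical ring $\bigoplus_mH^0(\tilde X,\omega^m)$ is generated by one Maass lift of weight four, and $\kappa(X_K)=0$.

(iii) For $D=40,55,56,71$ it is freely generated by two Maass lifts of weight four, and $\kappa(X_K)=1$.
\end{thrm}
\begin{proof}
Recall that $\mu\ge m$. In case (i) Table 2 gives $k\ge5m$, and Lemma \ref{crit} applies.

In the other cases let $F\ne0$ be symmetric of weight $4m$ with $\ord\,F\ge m$. Table 2 forces $\mu=m$, and equality in \eqref{key} whenever $g_i\ne0$. Thus $F$ is determined by its $m$-th Fourier--Jacobi coefficient, and each $g_i$ lies in a fixed space of dimension at most one. In case (ii) only one value of $i$ can occur. So the symmetric $m$-canonical forms span a space of dimension at most $1$ in case (ii) and at most $m+1$ in case (iii).

By \eqref{index}, each pair $(\delta,\Sigma)$ gives a Jacobi cusp form $\Theta_\delta\prod_{i=1}^6\vartheta(n_iy)$ of weight four and index $Q$. In case (iii) the two forms have different divisors and are linearly independent. Their Maass lifts are canonical forms by Proposition \ref{pluri}, and the monomials of degree $m$ in these lifts attain the bounds above. This determines the symmetric part. The full canonical ring is integral over it and therefore has the same transcendence degree.
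\end{proof}

\section{Hermitian modular forms for $\Q(\sqrt{-95})$ and $\Q(\sqrt{-119})$}

For the last two fields we use a different one-dimensional cusp. We take $$Q=[4,1,6]\;\;\text{for}\;D=95,\qquad Q=[4,3,8]\;\;\text{for}\;D=119.$$ Both forms represent $4$ and lie in the principal genus.

\begin{lem}\label{upper}
Every nonzero symmetric form $F$ of weight $k$ satisfies $k\ge4\,\ord\,F$.
\end{lem}
\begin{proof}
Put $m=\ord\,F$. Lemma \ref{lead} and Proposition \ref{rank2} give $$k\ge4m+\mu\Big(2+a+c-\Big\lceil\frac a2\Big\rceil-\Big\lceil\frac c2\Big\rceil-\Big\lceil\frac{a+b+c}3\Big\rceil-\Big\lceil\frac{a-b+c}3\Big\rceil\Big).$$ The coefficient of $\mu$ is $12-2-3-4-3=0$ for $[4,1,6]$ and $14-2-4-5-3=0$ for $[4,3,8]$.
\end{proof}

For the lower bound, abbreviate $\vartheta_{i,j}=\vartheta(ix+jy)$ and put $$\chi_1=\vartheta_{1,1}\vartheta_{1,-1}\vartheta_{0,2}^2,\qquad\chi_2=\vartheta_{1,2}\vartheta_{1,-2}\vartheta_{0,1}^2.$$ The following are Jacobi cusp forms of weight four and index $Q$:
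$$\begin{array}{c|cc}
D & \psi_i\;\;(i=1,2) & \psi_3\\ \hline
95 & \vartheta_{2,0}\vartheta_{1,1}\vartheta_{1,0}\vartheta_{0,1}\,\chi_i & \vartheta_{2,1}\vartheta_{1,1}\vartheta_{1,-2}\vartheta_{1,0}^2\vartheta_{0,1}^2\vartheta_{0,2}\\
119 & \vartheta_{2,0}\vartheta_{1,2}\vartheta_{1,1}\vartheta_{0,1}\,\chi_i & \vartheta_{2,1}\vartheta_{1,1}\vartheta_{1,0}\vartheta_{0,2}\,\chi_1
\end{array}$$

\begin{lem}\label{indep}
The functions $\psi_1/\psi_2$ and $\psi_3/\psi_2$ are algebraically independent.
\end{lem}
\begin{proof}
On $y=-2x$ the second function vanishes, while the first restricts to the nonconstant function $\vartheta(x)\vartheta(4x)^2/(\vartheta(5x)\vartheta(2x)^2)$. An irreducible relation would therefore be divisible by the second variable, which is impossible as $\psi_3\ne0$.
\end{proof}

Identify $M'/M$ with $\Z/D\Z$ in such a way that $-D\,N(\gamma)\equiv\gamma^2$ mod $D$. We use four types $(d,\gamma)$ for each field:
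\begin{align*}
D=95:&\quad(1,1),\;(1,39),\;(5,10),\;(11,26);\\
D=119:&\quad(1,1),\;(1,50),\;(2,11),\;(2,45).
\end{align*}

\begin{lem}\label{types}
(i) No $v\in M^+$ is orthogonal to vectors in $M'$ of two different types in the list.

(ii) The coordinates for $Q$ can be chosen such that $v_0$ is orthogonal to no vector in $M'$ of any of the four types.

(iii) For each of the four types there is a nonzero cusp form $G_{d,\gamma}$ of weight four which vanishes on all divisors $T^\perp$ of that type.
\end{lem}
\begin{proof}
(i) Suppose $T_1,T_2\in v^\perp$ have types $(d_1,\gamma_1)$ and $(d_2,\gamma_2)$. The integer $B=D\,(T_1,T_2)$ is congruent to $\pm2\gamma_1\gamma_2$ mod $D$. Since $v^\perp$ is negative semidefinite, $B^2\le4d_1d_2\le220$. For the six pairs of types, the least absolute residues of $2\gamma_1\gamma_2$ are $17,20,43,20,33,45$ when $D=95$, and $19,22,29,29,22,38$ when $D=119$. All of them exceed $\sqrt{220}$.

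(ii) A vector of $M'$ orthogonal to $v_0$ has norm $-d/D$, where $d$ is a value of the adjoint form $[c,-b,a]$. For $D=119$ this form represents neither $1$ nor $2$. For $D=95$ it represents neither $1$ nor $5$, and it represents $11$ only by one pair of opposite vectors. Their classes are $\pm26$ or $\pm31$. Multiplication by $39$ is an automorphism of the discriminant form which exchanges these two possibilities, so we can arrange that the classes are $\pm31$.

(iii) The numbers $d=1,2,5,11$ are represented by forms in the relevant principal genus, namely by the principal form, $[2,1,15]$, $[5,5,6]$ and $[4,1,6]$. The automorphisms of the discriminant form permute the solutions of $\gamma^2\equiv d$ transitively. So, for this part of the proof only, we may choose coordinates in which some $\ell\in A'$ has type $(d,\gamma)$. The kernel of $\ell$ in $A$ is generated by a vector on which $Q$ takes the value $d$.

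Restriction to $\ell(z)=0$ therefore sends Jacobi cusp forms of weight four and index $Q$ to classical Jacobi cusp forms of weight four and index $d$. The latter space is zero for $d=1,2,5$ and one-dimensional for $d=11$ \cite[sections 9--10]{EZ}. The dimension of the former space depends only on the discriminant form, so it is at least three by Lemma \ref{indep}. Hence some $\varphi\ne0$ vanishes on $\ell(z)=0$, and so do all $\varphi|V_n$ and the Maass lift of $\varphi$.

Since $d$ is squarefree, all vectors of type $(d,\gamma)$ are primitive in $L'$. By the Eichler criterion \cite[Proposition 3.3]{GHS2} they are $\Gamma$-equivalent up to sign. So the lift vanishes on all of the corresponding divisors.
\end{proof}

\begin{thrm}\label{three}
For $D=95$ and $D=119$ the fourfold $X_K$ has Kodaira dimension three.
\end{thrm}
\begin{proof}
Lemmas \ref{upper} and \ref{crit} give $\kappa(X_K)\le3$.

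For each of the four types, the product $$\Phi_{d,\gamma}=P_{d,\gamma}\,G_{d,\gamma}^3$$ is a nonzero holomorphic modular form of weight $15$. Let $v\in M^+$, and use the expansion \eqref{borch} in a Weyl chamber whose closure contains $v$. Every $T$ that occurs satisfies $(T,v)\ge0$. If $(T,v)=0$ then $N(T)\le0$, and $c(T)\ne0$ forces $T$ to have type $(d,\gamma)$. Multiplying the Fourier series, we find $\ord_v\Phi_{d,\gamma}\ge3$ for all $v$, and $\ord_v\Phi_{d,\gamma}\ge4$ unless $v$ is orthogonal to a vector of type $(d,\gamma)$.

Let $\Phi$ be the product of the four forms $\Phi_{d,\gamma}$. It has weight $60$, and Lemma \ref{types} shows that $$\ord\,\Phi\ge15,\qquad\ord_{v_0}\Phi\ge16.$$ By Proposition \ref{pluri}, $\Phi$ is a $15$-canonical form, and the Maass lifts $F_1,F_2,F_3$ of $\psi_1,\psi_2,\psi_3$ are canonical forms.

By Lemma \ref{indep}, the field $\C(F_1/F_2,F_3/F_2)$ has transcendence degree two and the valuation $\ord_{v_0}$ is trivial on it. The valuation is then also trivial on every algebraic extension of this field inside the function field of $X_K$. But $\Phi/F_2^{15}$ has positive valuation, so it is transcendental over this field. The pluricanonical forms $F_1,F_2,F_3,\Phi$ are therefore algebraically independent, and $\kappa(X_K)\ge3$.
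\end{proof}

\end{document}
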